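\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bn}{\mathbf n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ex}{\wedge^2_\mu}
\newcommand{\Sy}{\operatorname{Sym}^2_\mu}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[An Exact Formula for Shalika Periods]{An Exact Formula for Shalika Periods on the Discrete Spectrum of Inner Forms of $GL_{2n}$}
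\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a central simple algebra over a number field. When $A$ is a quaternion algebra, Gan and Takeda determined which cuspidal representations of $GL_2(A)$ have non-zero Shalika period. We compute the square of the period exactly, for every $A$ and every representation in the discrete spectrum, cuspidal or residual. It is a product of exterior and symmetric square $L$-values and of regularized integrals of matrix coefficients. We determine when these local factors vanish. We also show that in the tempered case they give the Plancherel decomposition of the Shalika space, over any local field of characteristic zero.
\end{abstract}

\maketitle

\section{\bf Introduction}

Fix a number field $F$, with adele ring $\A$, and a central simple $F$-algebra $A$ of degree $n$. Then $G=GL_2(A)$ is an inner form of $GL_{2n}$. Its Shalika subgroup $S$ is the unit group of the algebra
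\[ R=\{h(x,y)=\sm xy0x : x,y\in A\}. \]
Fix a non-trivial character $\psi$ of $F\backslash\A$ and a unitary Hecke character $\mu$. On a central simple algebra, we compose $\psi$ with the reduced trace, and $\mu$ and $|\cdot|$ with the reduced norm. We write $\pi[s]=\pi\otimes|\cdot|^s$. The Shalika character is $\theta(h(x,y))=\mu(x)\psi(x^{-1}y)$.

Let $\pi$ be an irreducible constituent of the discrete spectrum of $G$, with central character $\mu^n$. The Shalika period of a smooth vector $f\in\pi$ is
\[ \cS(f)=\int_{[PA^\times]}\Big(\int_{[A]}f\big(h(1,y)h(x,0)\big)\psi(-y)\,dy\Big)\mu(x)^{-1}\,dx, \]
where $[H]=H(F)\backslash H(\A)$. Here, and in the Petersson product $\langle\,,\rangle$ on $[PG]$, the measures have total mass $1$.

By \cite{MW1,B,BR}, the Jacquet-Langlands lift $\Pi$ of $\pi$ is the Langlands quotient of
\[ \Sigma[\tfrac{k-1}2]\times\Sigma[\tfrac{k-3}2]\times\dots\times\Sigma[\tfrac{1-k}2] \]
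for a unique $k$ and a unique unitary cuspidal representation $\Sigma$ of $GL_{2n/k}(\A)$. Put $\Ex=\wedge^2\otimes\mu^{-1}$ and $\Sy=\operatorname{Sym}^2\otimes\mu^{-1}$. We call $\Sigma$ {\em $\mu$-symplectic} if the partial $L$-function $L^T(s,\Sigma,\Ex)$ has a pole at $s=1$.

For $A$ split and $\pi$ cuspidal, Jacquet and Shalika \cite{JS} proved that $\cS\neq0$ exactly when $\Sigma$ is $\mu$-symplectic. Jacquet and Martin \cite{JM} began the study of the non-split case; see also \cite{JNQ}. For quaternion algebras, a complete criterion was found in \cite{GT} by means of the theta correspondence.

\begin{Thm}[Gan-Takeda]\label{T:GT}
Let $A$ be a quaternion division algebra split at infinity, and let $\pi$ be cuspidal. If $k=1$, then $\cS\ne0$ if and only if $\Sigma$ is $\mu$-symplectic and there is no ramified place $v$ of $A$ at which $\pi_v$ is induced from two representations of $A_v^\times$ with central character $\mu_v$. If $k=2$, then $\cS\neq0$ if and only if $\Sigma$ is $\mu$-symplectic.
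\end{Thm}

Our purpose is to find the {\em value} of the period, with no condition on $A$ or $\pi$. For a matrix coefficient $c$ of $\pi_v$ and $\Phi\in C_c^\infty(R_v)$, consider the zeta integral
\[ Z(s,c,\Phi)=\int_{S(F_v)}c(h)\Phi(h)\theta(h)^{-1}|x|^s\,dh,\qquad h=h(x,y),\quad dh=\frac{dx\,dy}{|x|^{2n}}, \]
where $dx$ and $dy$ are self-dual for $\psi_v$. It converges for $\Re s\gg0$ and continues meromorphically. Using Shahidi's $\gamma$-factors, set
\[ \Gamma_v(s)=\prod_{j=0}^{k-1}\gamma(s-j,\Sigma_v,\Ex,\psi_v),\qquad \alpha_v(c,\Phi)=\Gamma_v(s)Z(s,c,\Phi)\big|_{s=0}. \]
When $\Phi(0)=1$, this is a regularized integral of $c\,\theta^{-1}$ over $S(F_v)$ modulo the center. Its finiteness is part of Thm. \ref{T:local} below.

\begin{Thm}\label{T:main}
(i) The outer integral defining $\cS(f)$ converges absolutely.

(ii) If $\Sigma$ is not $\mu$-symplectic, then $\cS=0$.

(iii) Suppose that $\Sigma$ is $\mu$-symplectic. Let $f,f'\in\pi$ be factorizable, and let $T$ be a finite set of places, containing the archimedean ones, outside which $A,\psi,\mu,f,f'$ are unramified. Write $\langle\pi(g)f,f'\rangle=\prod_{v\in T}c_v(g_v)$ for $g\in G(F_T)$. Then for all $\Phi_v\in C_c^\infty(R_v)$,
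\[ \cS(f)\overline{\cS(f')}\prod_{v\in T}\Phi_v(0)=\Delta^T\,\frac{\Res_{s=1}L^T(s,\Sigma,\Ex)}{L^T(1,\Sigma,\Sy)}\prod_{j=2}^k\frac{L^T(j,\Sigma,\Ex)}{L^T(j,\Sigma,\Sy)}\prod_{v\in T}\alpha_v(c_v,\Phi_v), \]
where
\[ \Delta^T=\frac{\zeta^T(n+1)\cdots\zeta^T(2n)}{\Res_{s=1}\zeta^T(s)\cdot\zeta^T(2)\cdots\zeta^T(n)}. \]
\end{Thm}

For $n=1$ this is the known formula for Whittaker coefficients on $GL_2$ (see \cite{LM}). For $A$ split and $k=1$, the integral of \cite{JS} factorizes the period in terms of Whittaker functions. These are not available in the other cases.

Our first local result decides when $\alpha_v$ vanishes. Call a local parameter $\mu$-symplectic if it preserves a symplectic form with similitude character $\mu_v$. Let $d_v$ be the index of $A_v$. Let $o_v$ be the number of irreducible summands $\sigma$ of the parameter of $\Sigma_v$, counted with multiplicity, such that
\[ \text{$\sigma$ is $\mu$-symplectic and the integer $k\dim\sigma/d_v$ is odd.} \]

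\begin{Thm}\label{T:local}
Suppose that $\Sigma_v\cong\Sigma_v^\vee\otimes\mu_v$. Then $\Gamma_v(s)Z(s,c,\Phi)$ is holomorphic at $s=0$. Its least order of vanishing there, as $c$ and $\Phi$ vary, is $o_v$.
\end{Thm}

\begin{Cor}
A discrete automorphic representation $\pi$ has non-zero Shalika period if and only if $\Sigma$ is $\mu$-symplectic and $o_v=0$ for all $v$.
\end{Cor}

For $n=2$ this contains Thm. \ref{T:GT}. The representations excluded there are those with $o_v=2$. Some of them have local Shalika functionals, and \cite{GT} uses this to show that the naive local-global principle fails. In the period formula the failure appears as a zero of $\Gamma_v$ which no pole of $Z$ cancels.

Our second local result shows that the factors $\alpha_v$ are the natural ones. Let $F$ now be a local field of characteristic zero. Let $\mathcal T$ be the set of irreducible tempered representations of $G$ with $\mu$-symplectic parameter, and define $\alpha_\pi$ for $\pi\in\mathcal T$ as above, with $k=1$. Write $\tau^*=\tau^\vee\otimes\mu$. The {\em regular} points of $\mathcal T$, which are dense, are the products
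\[ \pi=\tau_1[it_1]\times\tau_1^*[-it_1]\times\dots\times\tau_a[it_a]\times\tau_a^*[-it_a]\times\sigma_1\times\dots\times\sigma_b \]
of pairwise distinct discrete series in which each $\sigma_j$ is $\mu$-symplectic. In these local coordinates, define a measure on the regular set by
\[ dm(\pi)=2^{-b}\,|\gamma^*(0,\pi,\Sy,\psi)|\,\prod_{j=1}^a\frac{dt_j}{2\pi}, \]
where $\gamma^*(0,\cdot)$ is the leading Taylor coefficient at $s=0$. Give $G$ the measure $|g|^{-2n}dg$, with $dg$ self-dual on $M_2(A)$. For a Harish-Chandra Schwartz function $f$ put $f_\pi(g)=\operatorname{tr}(\pi(g)\pi(f^\vee))$, where $f^\vee(g)=f(g^{-1})$. Call $f$ a {\em wave packet} if it is $K$-finite on both sides and $\pi\mapsto f_\pi$ has compact support. Over a $p$-adic field this is no restriction.

\begin{Thm}\label{T:planch}
For $\pi\in\mathcal T$ one has $\alpha_\pi(c,\Phi)=\Phi(0)\,\epsilon(\frac12,\pi,\Ex,\psi)\,\alpha^+_\pi(c)$, where $\alpha^+_\pi$ defines a positive semi-definite Hermitian form on $\pi$ which is $(S,\theta)$-equivariant in each variable. For every wave packet $f$,
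\[ \int_Sf(h)\theta(h)^{-1}\,dh=\int_{\mathcal T}\alpha_\pi^+(f_\pi)\,dm(\pi). \]
\end{Thm}

This is the Plancherel formula for $L^2(S\backslash G,\theta)$. Thus, in the tempered case, Thm. \ref{T:main} is an Euler factorization of the kind predicted by Sakellaridis and Venkatesh \cite{SV}. For the split $p$-adic group and trivial $\mu$, a Plancherel formula was proved by Duhamel \cite{D}, using Whittaker models.

Our main tool is the Shalika functional attached to the open orbit on $\pi[\frac s2]\times\pi^*[-\frac s2]$, a representation of $GL_4(A)$. The idea of detecting a period through the pole of such a functional on a doubled group is due to Matringe, Offen and Yang \cite{MOY}, following Jacquet, Lapid and Rogawski \cite{JLR}. Using local techniques from \cite{M2}, they obtained non-vanishing criteria for linear, twisted linear and Galois periods when $k=1$, also with a local obstruction. To get an exact formula on the whole discrete spectrum, we identify the local functional with $Z(s,c,\Phi)$ in Section \ref{S:open}, and prove a residue formula for non-cuspidal data in Section \ref{S:eis}. Thm. \ref{T:main} is deduced in Section \ref{S:proof} from two local statements. These are proved in Sections \ref{S:ds} and \ref{S:general}, where we find the order of the local functional for every irreducible unitary representation. Section \ref{S:planch} proves Thm. \ref{T:planch} by a spectral limit, a method introduced by Beuzart-Plessis \cite{BP} and used in \cite{D}.

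\section{\bf Preliminaries}\label{S:prelim}

Except in Sections \ref{S:eis} and \ref{S:proof}, $F$ is a local field of characteristic zero. Let $D$ be a central division algebra of degree $d$, and $G_m=GL_m(D)$. For even $m$ we write $G_m=GL_2(A)$ and $md=2n$. Representations are smooth of finite length. In the archimedean case they are Casselman-Wallach representations, tensor products are completed and functionals are continuous. We write $\omega_\pi$ for the central character, $\pi^*=\pi^\vee\otimes\mu$, and $\beta:\pi\otimes\pi^*\to\mu$ for the natural pairing. The symbol $\doteq$ means equality up to a nowhere vanishing entire function.

An irreducible $\pi$ is the Langlands quotient of a standard module $\delta_1\times\dots\times\delta_r$, in which it has multiplicity one. The $\delta_i$ are essentially square-integrable, with real exponents $e(\delta_1)\ge\dots\ge e(\delta_r)$. The parameter $\phi_\pi$ is the sum of the parameters of their Jacquet-Langlands lifts, and local factors of $\pi$ are those of $\phi_\pi$. For an irreducible parameter $\sigma$, put $\eta(\sigma)=1$ if $\Ex\sigma$ contains the trivial representation, $\eta(\sigma)=-1$ if $\Sy\sigma$ does, and $\eta(\sigma)=0$ otherwise. We use the following known facts.

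\vskip 5pt\noindent
(a) Shahidi's $\gamma$-factors for $\Ex$ and $\Sy$ are multiplicative and give the global functional equations \cite{Sh2}. They equal the Artin factors up to roots of unity \cite{H}. For unitary cuspidal $\Sigma$, neither partial $L$-function vanishes at $s=1$ \cite{Sh3}. Their product is $L^T(s,\Sigma\times\Sigma\otimes\mu^{-1})$. For real $s$, the sign of $\epsilon(s,\phi\otimes\phi^\vee,\psi)$ is $\det\phi(-1)^{\dim\phi-1}$; this is \cite{BH} in the $p$-adic case and is elementary otherwise.

\vskip 5pt\noindent
(b) Let $M:\pi_1\times\pi_2\to\pi_2\times\pi_1$ be the standard intertwining operator, defined with a permutation matrix and self-dual measures. Put
\[ N=\frac{L(1,\pi_1\times\pi_2^\vee)}{L(0,\pi_1\times\pi_2^\vee)}\,M, \]
a meromorphic function of the twists of $\pi_1$ and $\pi_2$. On $\delta_1\times\delta_2$, the composite $N\circ N$ is a positive constant. Moreover $N$ is holomorphic if $e(\delta_1)\geq e(\delta_2)$, and invertible if $e(\delta_1)=e(\delta_2)$. See \cite{Ar,Sh1} and \cite[Ch. 2, Lemma 2.1]{AC}. So there are operators $N$ between any two orderings of a product of $\delta_i$'s, and they are transitive up to positive constants. Those leaving a standard ordering are holomorphic. The one to the reverse ordering has the Langlands quotient as its image.

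\vskip 5pt\noindent
(c) A product of irreducible unitary representations is irreducible \cite{Be,Se,BR}. Its Langlands data are the union of those of the factors.

\vskip 5pt\noindent
(d) The discrete spectrum of $G_m$ over a number field satisfies multiplicity one and strong multiplicity one \cite{B,BR}.

\section{\bf The Open Orbit Functional}\label{S:open}

Put $B=M_m(D)$ and $\bG=GL_2(B)$. Let $\bP$ be the upper block triangular subgroup, and write
\[ \Delta g=\sm g00g,\quad \bn(X)=\sm1X01,\quad\bar\bn(X)=\sm10X1,\quad w=\sm0110. \]
The Shalika subgroup $\bS$ of $\bG$ has the character $\Delta g\,\bn(X)\mapsto\mu(g)\psi(X)$. For a representation $\pi$ of $G_m$, define a Shalika functional on $I(\pi,s)=\pi[\frac s2]\times\pi^*[-\frac s2]$ by
\[ J_\pi(\varphi,s)=\int_B\beta\big(\varphi(w\bn(X))\big)\psi(-X)\,dX. \]
Like an intertwining integral, it converges for $\Re s\gg0$. On sections supported in the open orbit $\bP w\bS$ it is entire, and non-zero for every $s$.

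Given $m=m_1+m_2$, we cut matrices in $\bG$ into blocks of sizes $m_1,m_2,m_1,m_2$. Then $n_{ij}(\cdot)$ denotes an elementary block matrix, and $\kappa$ the permutation matrix exchanging the two middle blocks. In the next two lemmas, $\kappa$ refers to $m_1=m_2$.

\begin{Lem}\label{L:orbits}
Let $\ell\neq0$ be a Shalika functional on $I(\pi,s)$.

(i) If $m$ is even, then $\ell$ is non-zero on some section supported in the cell $\bP\bar\bn(B)\kappa$.

(ii) Suppose that $F$ is $p$-adic and that $\ell$ kills the sections supported in the open orbit. Then for some $j$ with $0<2j\le m$, the center of $G_{2j}$ has the eigencharacter $\mu^{jd}$ on the normalized Jacquet module of $\pi[\frac s2]$ of type $(2j,m-2j)$.
\end{Lem}

\begin{proof}
Identify $\bP\backslash\bG$ with the Grassmannian of $m$-dimensional subspaces of $V\oplus V$, where $V=D^m$. There are finitely many $\bS$-orbits. Each contains a subspace $W=U_1\oplus U_2$, with stabilizer
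\[ \bS_W=\{\Delta g\,\bn(X): gU_1=U_1,\ gU_2=U_2,\ XU_2\subset U_1\}. \]
The open orbit is $U_1=0$. The elements $\bn(X)$ with $XU_2=0$ and $XV\subset U_1$ act trivially on $W$ and on $(V\oplus V)/W$. Hence they act trivially on the fiber of the inducing bundle at $W$, and unipotently on transverse jets. If $U_1\not\subset U_2$, then $\psi$ is non-trivial on these elements. By Bruhat theory, such an orbit carries no equivariant distribution.

Suppose that $U_2=U_1\oplus U'$ and $m$ is even. Choose $X_0\in\operatorname{End}U'$ whose kernel and image are the same space $U''$. As $t\to\infty$, $\bn(tX_0)W$ tends to $U\oplus U$ with $U=U_1\oplus U''$. This point is in the orbit of $\kappa$. So the $\bS$-translates of the cell cover all orbits with $U_1\subset U_2$, and (i) follows by a partition of unity.

In (ii), some orbit with $U_1\subset U_2$ and $j=\dim U_1>0$ carries an equivariant functional. The elements $\Delta(1+a)\bn(b)$, with $a,b\in\Hom(V/U_1,U_1)$, act trivially on $(V\oplus V)/W$. On $W$ they give the unipotent radical of the stabilizer of $U_1\oplus U_1$. So the functional on the fiber factors through the stated Jacquet module. Now let $g$ be the scalar $z$ on $U_1$ and $1$ on a complement. At $\Delta g$, the modulus characters of $\bS_W$, of the parabolic fixing $W$, and of the parabolic of type $(2j,m-2j)$ in $GL(W)$ are the powers of $|z|_F^{d^2}$ with exponents $2j(m-j)$, $2jm$ and $2j(m-2j)$. The first exponent is half the sum of the other two, so the moduli cancel. What remains is $\mu(g)=\mu(z)^{jd}$.
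\end{proof}

The next computation connects $J_\pi$ with the zeta integral of the introduction.

\begin{Lem}\label{L:slice}
Let $m$ be even and $\iota=\sm{-1}001\in GL_2(A)$. Let $\varphi_s$ be the section supported in $\bP\bar\bn(B)\kappa$ with $\varphi_s(\bar\bn(Y)\kappa)=\tilde\Phi(Y)\,v\otimes v'$, where $\tilde\Phi\in C_c^\infty(B)$. Then
\[ J_\pi(\varphi_s,s)=\mu(-1)^nZ(s,c,\Phi), \]
where $c(g)=\beta(\pi(\iota g)v\otimes v')$ and $\Phi(h(x,y))=\int_R\tilde\Phi\big(\sm00xy+Y\big)\,dY$. Every $\Phi\in C_c^\infty(R)$ arises in this way.
\end{Lem}

\begin{proof}
Write $X=\sm{x_1}{x^{-1}}{x_3}{x_4}$. Then $w\bn(X)=\sm{g_1}*0{g_2}\bar\bn(Y)\kappa$, with
\[ g_1=\begin{pmatrix}0&1\\-x&-xx_1\end{pmatrix},\quad g_2=\begin{pmatrix}0&x^{-1}\\1&x_4\end{pmatrix},\quad Y=\begin{pmatrix}-x_4x&x_3-x_4xx_1\\x&xx_1\end{pmatrix}. \]
We have $g_2^{-1}g_1=\iota h$, where $h=h(x,y)$, $x=Y_{21}$ and $y=Y_{22}-Y_{11}$. Also $\mu(g_2)\psi(-X)=\mu(-1)^n\theta(h)^{-1}$. The inducing character contributes $|x|^{2n+s}$, and $dX=|x|^{-4n}dY$. It remains to integrate along $R$, which is the kernel of $Y\mapsto(x,y)$.
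\end{proof}

\begin{Lem}\label{L:temp}
(i) If $\pi$ is tempered, then $J_\pi$ and $Z$ converge absolutely for $\Re s>0$.

(ii) Harish-Chandra Schwartz functions on $G$ are integrable over $S$.

(iii) Let $c$ be a matrix coefficient of a discrete series $\delta$ of $G$. If $\omega_\delta\neq\mu^n$, then $sZ(s,c,\Phi)\to0$ as $s\to0^+$. If $\omega_\delta=\mu^n$, the limit is a fixed non-zero multiple of $\Phi(0)\int_{S/F^\times}c\,\theta^{-1}$, and this integral converges absolutely.
\end{Lem}

\begin{proof}
Tempered matrix coefficients are dominated by Harish-Chandra's function $\Xi$. So for (i) we may omit $\psi$ and $\mu$, let $\pi$ be induced from the trivial character of a minimal parabolic, and take the spherical section $\varphi^0$. Then $J_\pi$ becomes the intertwining integral $\int_B\varphi^0(w\bn(X))dX$ of a minimal principal series. This is finite for $s>0$, and is $O(s^{-b})$ as $s\to0^+$ for some $b$.

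By Lemma \ref{L:slice}, $\int_S\Xi(h)\Phi(h)|x|^sdh$ obeys the same bound for $\Phi\geq0$. Integrating over the center, we get
\[ \int_{S/F^\times}\Xi(h)\,(|x|/\|h\|^n)^s\,dh=O(s^{-b}). \]
Now $\log(\|h\|^n/|x|)$ is comparable to the logarithmic height of $h$ in $PG$. Taking $s=1/t$, we see that the integral of $\Xi$ over the elements of logarithmic height at most $t$ is $O(t^b)$. This gives (ii) and the convergence in (iii). Finally, integrate first over the center in $Z(s,c,\Phi)$. This is a Tate integral, and (iii) follows by dominated convergence.
\end{proof}

Now let $m=m_1+m_2$, with corresponding parabolic $Q\subset G_m$. Given Shalika functionals $\ell_i$ on representations $I_i$ of $G_{2m_i}$, define a functional on $I_1\times I_2$ (compare \cite{M1}) by
\[ (\ell_1\star\ell_2)(\varphi)=\int_{Q\backslash G_m}\int(\ell_1\otimes\ell_2)\big(\varphi(\kappa\, n_{23}(y)\Delta g)\big)\,dy\;\mu(g)^{-1}dg. \]

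\begin{Lem}\label{L:mult}
(i) This integral converges, preserves holomorphy in parameters, and defines a Shalika functional. It is non-zero if $\ell_1$ and $\ell_2$ are.

(ii) We have $J_{\pi_1\times\pi_2}=(J_{\pi_1}\star J_{\pi_2})\circ M_{23}$, where $M_{23}$ exchanges the middle factors of $\pi_1\times\pi_2\times\pi_1^*\times\pi_2^*$.
\end{Lem}

\begin{proof}
We have
\begin{equation}\label{E:exchange}
n_{23}(y)n_{12}(z)=n_{12}(z)n_{13}(-zy)n_{23}(y).
\end{equation}
So right translation of $\varphi$ by $n_{12}(z)$ multiplies the integrand at $g=1$ by $\psi(-zy)$. The integrand therefore has compact support in $y$ if $F$ is $p$-adic. If $F$ is archimedean, it decays rapidly, by differentiation in $z$ and moderate growth. Both statements are locally uniform in parameters. The inner integral transforms under $Q$ by $\delta_Q\mu$, so the outer one makes sense, and the result is an equivariant integral over the $\bS$-orbit of $\kappa$. For $g$ in the unipotent radical opposite to $Q$, the elements $\kappa n_{23}(y)\Delta g\,\kappa^{-1}$ fill a linear subspace of the big cell of the flag variety. Sections supported in that cell give the non-vanishing.

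For (ii), the pairing for $\pi_1\times\pi_2$ is the integral of $\beta_1\otimes\beta_2$ over $Q\backslash G_m$. Move this integration past $w\bn(X)$. Write $w=s_2s_1s_3s_2$ as a product of block transpositions. From left to right, these four factors account for the blocks $(1,4)$, $(1,3)$, $(2,4)$ and $(2,3)$ of $\bn(X)$. The first integration is $M_{23}$, the next two are $J_{\pi_1}$ and $J_{\pi_2}$, and the last is the integral over $y$.
\end{proof}

\begin{Cor}\label{C:mero}
Let $\pi$ be irreducible. Then $J_\pi$ continues meromorphically and has no zeros. It is rational in $q^{-s/2}$ if $F$ is $p$-adic, and its poles have bounded imaginary part if $F$ is archimedean. The functional
\[ J^\natural_\pi(s)=\frac{L(s+1,\pi,\Sy)}{L(s,\pi,\Ex)}\,J_\pi(s) \]
takes the value $1$ on the normalized spherical section when all data are unramified.
\end{Cor}

\begin{proof}
In the $p$-adic case, Lemma \ref{L:orbits}(ii) shows that the Shalika functional is unique for generic $s$, so Bernstein's continuation principle applies. In the archimedean case, $\pi$ is a quotient of a minimal principal series, and Lemma \ref{L:mult} reduces us to $m=1$. There $J_\pi$ is a Jacquet integral, which is entire \cite[15.4]{W}. For unramified data, \eqref{E:exchange} confines $y$ to integral matrices. The value then follows from Lemma \ref{L:mult}(ii), the Gindikin-Karpelevich formula, and the value $L(s+1,\chi^2\mu^{-1})^{-1}$ of the Jacquet integral on $GL_2$.
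\end{proof}

Note that Lemma \ref{L:mult}(ii) remains true with $J^\natural$ and $N$ in place of $J$ and $M$.

\section{\bf Shalika Periods of Eisenstein Series}\label{S:eis}

In this section $F$ is a number field, $m$ is arbitrary, and measures are Tamagawa measures. After twisting and shifting $s$, we may assume that $\mu$ and all central characters are trivial on $\R_{>0}\subset\A^\times$.

For a smooth automorphic form $f$ on $\bG$ with central character $\mu^{md}$, define a function on $[PG_m]$ by
\[ f^\psi(g)=\mu(g)^{-1}\int_{[B]}f(\bn(X)\Delta g)\psi(-X)\,dX. \]
For $0<i<m$, let $Q_i\subset G_m$ and $\bQ_i\subset\bG$ be the parabolics of types $(i,m-i)$ and $(2i,2m-2i)$. Let $\xi$ be an automorphic form relative to $\bQ_i$, such as the constant term $f_{\bQ_i}$. Let $\xi^{\psi,\psi}$ be its Fourier coefficient along the unipotent parts of the Shalika subgroups of the two Levi blocks, and put
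\[ \xi^\flat(g)=\mu(g)^{-1}\int\xi^{\psi,\psi}(\kappa\,n_{23}(y)\Delta g)\,dy. \]
Here $y$ is adelic, and the integral converges by \eqref{E:exchange}, as in Lemma \ref{L:mult}.

Let $z_t\in\R_{>0}$ be the idele of norm $e^t$, and $a_t=\prod_i\operatorname{diag}(z_{t_i}1_i,1_{m-i})$. A Siegel set of $PG_m$ consists of elements $a_tg$ with all $t_i\ge0$ and $g$ in a compact set. Its measure has density $\delta_0(a_t)^{-1}$ in $t$, where $\delta_0$ is the modulus of the minimal parabolic. Put $|t|=\sum|t_i|$, and
\[ u(t)=\delta_0(a_t)^{-1}f^\psi(a_tg),\qquad u_i(t)=\delta_0(a_t)^{-1}(f_{\bQ_i})^\flat(a_tg). \]
By the exponents of $f$ along $\bQ_i$, we mean those of $\delta_{\bQ_i}^{-1/2}f_{\bQ_i}$ under $t\mapsto\operatorname{diag}(z_t1_{2i},1)$.

\begin{Lem}\label{L:asymp}
(i) There is a constant $C$ such that, for every multi-index $\nu$ and every $b>0$,
\[ \partial^\nu u\ll e^{C|t|},\qquad\partial^\nu(u-u_i)\ll e^{C|t|-bt_i}. \]
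In the variable $t_i$, the function $u_i$ is an exponential polynomial whose exponents are among those of $f$ along $\bQ_i$.

(ii) If the exponents of $u_i$ have real part $<\lambda_i$ for each $i$, then $u(t)\ll e^{\sum\lambda_it_i}$.

The bounds are continuous in $f$ and locally uniform in holomorphic families.
\end{Lem}

\begin{proof}
Derivatives in $t$ are right derivatives of $f$, so in (i) we may take $\nu=0$. The function $f^\psi$ has uniform moderate growth. Hence it differs from its constant term along $Q_i$ by $O(e^{C|t|-bt_i})$ \cite[I.2.10]{MW2}.

Let $f'$ be the Fourier coefficient of $f$ along the group generated by $n_{12}$, $n_{13}$, $n_{14}$, $n_{24}$, $n_{34}$, for the character which is $\psi$ on $n_{13}$ and $n_{24}$ and trivial on the other blocks. Expand along $n_{12}$ and use \eqref{E:exchange}, as in \cite{JS}. This shows that the constant term of $f^\psi$ at $a_tg$ is
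\[ \mu(g)^{-1}\delta_{Q_i}(a_t)^{-1}\int f'(\Delta a_t\,n_{23}(y)\Delta g)\,dy. \]
The group $n_{32}$ stabilizes our character. If we replace $f'$ by its average over $[n_{32}]$, we obtain $(f_{\bQ_i})^\flat(a_tg)$. Each root in $n_{32}$ is at least $e^{t_i}$ on $\Delta a_t$. So integration by parts along $n_{32}$ bounds the change in the integrand by $e^{C|t|-bt_i}$ times a power of $1+\|y\|$. By \eqref{E:exchange}, the finite part of $y$ stays in a compact set, and applying the same bound to derivatives of $f$ along $n_{12}$ gives rapid decay in $y$. This proves the estimate. The statement on exponents follows from $\delta_{\bQ_i}^{1/2}(\kappa\Delta a_t\kappa^{-1})=\delta_{Q_i}(a_t)^2$.

For (ii), choose $p_i$ with $p_i(\partial_i)u_i=0$ and with roots of real part $<\lambda_i'<\lambda_i$. Fix a small $\epsilon>0$ and put $t_i'=\min(t_i,\epsilon|t|)$. If $t'_i<t_i$, then by (i), $p_i(\partial_i)\partial^\nu u$ is smaller than any exponential in $|t|$ while the $i$-th variable runs over $[t_i',t_i]$. Solve these differential equations one variable at a time. Up to a negligible error, this gives
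\[ u(t)\ll e^{\sum\lambda'_i(t_i-t_i')}\max_\nu|\partial^\nu u(t')|, \]
with $\nu$ in a finite set. Since $|t'|\le m\epsilon|t|$, (ii) follows for $\epsilon$ small.
\end{proof}

The exponents of a square-integrable automorphic form have negative real parts \cite[I.4.11]{MW2}. For such a form, $f^\psi$ is therefore integrable, continuously in $f$. This proves Thm. \ref{T:main}(i).

Let $\pi$ be in the discrete spectrum of $G_m$. Realize $\pi^*$ on the functions $\mu\bar f$ with $f\in\pi$, and put $\beta(f\otimes f')=\int_{[PG_m]}ff'\mu^{-1}$. The adelic integral $J_\pi(\varphi,s)$ is Eulerian for $\Re s\gg0$, and it continues meromorphically by Cor. \ref{C:mero}.

\begin{Prop}\label{P:global}
Let $\varphi_s$ be a factorizable holomorphic section of $I(\pi,s)$.

(i) We have $J_{\pi^*}(M(s)\varphi_s,-s)=J_\pi(\varphi_s,s)$.

(ii) Suppose that $m$ is even and $\omega_\pi=\mu^n$, and let $Q=Q_{m/2}$. Then $J_\pi(\varphi_s,s)$ has at most a simple pole at $s=0$. The residue is $-\frac1n\cZ(\varphi_0-M(0)\varphi_0)$, where
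\[ \cZ(\varphi)=n^2\int_{Q(\A)\backslash G(\A)}\int(\cS\otimes\cS)\big(\varphi(\kappa\,n_{23}(y)\Delta g)\big)\,dy\;\mu(g)^{-1}dg. \]
\end{Prop}

\begin{proof}
Let $E_s$ be the Eisenstein series of $\varphi_s$. It is a meromorphic family of smooth automorphic forms, holomorphic at $s=0$ \cite{L}. By the constant term formula \cite[\S6]{BL}, its exponents along $\bQ_i$ have the form
\begin{equation}\label{E:exp}
\lambda+(a_1-a_2)ds/2,\qquad a_1+a_2=2i,\quad0\le a_1,a_2\le m.
\end{equation}
Here $\lambda$ is the sum of an exponent of $\pi$ of type $(a_1,m-a_1)$ and one of $\pi^*$ of type $(a_2,m-a_2)$. So $\Re\lambda<0$, unless $m=2i$ and $\{a_1,a_2\}=\{0,m\}$. The two exceptional terms are $\varphi_s$ and $M(s)\varphi_s$. We write the proof for $m=2p$. For odd $m$ one omits the exceptional terms throughout.

\vskip 5pt\noindent{\bf Step 1: estimates.}
Put $F^+=\varphi_s^\flat$ and $F^-=(M(s)\varphi_s)^\flat$. Define $H(\operatorname{diag}(x_1,x_2))=\frac1n\log(|x_1|/|x_2|)$, and extend $H$ by the Iwasawa decomposition for $Q$. Under left translation by $\operatorname{diag}(z_t,1)$, the functions $F^\pm$ transform by $\delta_Qe^{\pm nst}$. Put $|t|'=\sum_{i\ne p}t_i$.

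There is an $\epsilon>0$ with the following property. For any $\epsilon'>0$ and all sufficiently small $s$,
\begin{equation}\label{E:bound}
\delta_0^{-1}E_s^\psi,\ \ \delta_0^{-1}F^\pm\ \ll\ e^{-\epsilon|t|'+\epsilon'|t|}\qquad\text{at }a_tg.
\end{equation}
For $E_s^\psi$ this is Lemma \ref{L:asymp}(ii). For $F^\pm$, move $a_t$ to the left, apply the same lemma to $\pi$ and $\pi^*$, and control the integral over $y$ by \eqref{E:exchange}. In that case the bound also holds for $t_p<0$.

By Lemma \ref{L:asymp}(i), $\delta_0^{-1}(E_s^\psi-F^+-F^-)$ satisfies an approximate differential equation in $t_p$ whose roots have negative real part. Solving it as before gives a bound $e^{-\epsilon_1t_p+C_1|t|'}$ with $\epsilon_1>0$. Together with \eqref{E:bound}, this gives exponential decay in $|t|$. So $E_s^\psi-F^+-F^-$ is integrable on the Siegel set, uniformly for $s$ near $0$.

\vskip 5pt\noindent{\bf Step 2: a regularized period.}
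Choose a function $\varrho\ge0$, supported in the Siegel set, whose $PG(F)$-translates sum to $1$. Let $\varrho_Q$ be the sum of its translates under $Q(F)/F^\times$. By reduction theory, on a Siegel set for $Q$ we have $\varrho_Q=1$ for $t_p\gg0$ and $\varrho_Q=0$ for $t_p\ll0$. Hence $\varrho_Q-1_{H>0}$ is supported where $|t_p|\ll1+|t|'$. By Step 1,
\[ \mathcal R(s)=\int_{PG(\A)}\varrho\,(E_s^\psi-F^+-F^-)+\int_{Q(F)\backslash PG(\A)}(\varrho_Q-1_{H>0})(F^++F^-) \]
is holomorphic near $0$. For small $s$ with $\Re s>0$, $F^+$ is integrable over $H\le0$ and $F^-$ over $H>0$. By unfolding, the integral
\[ \mathcal P(\varphi_s)=\int_{[PG]}\Big(E_s^\psi(g)-\sum_{\gamma\in Q(F)\backslash G(F)}F^+(\gamma g)\Big)dg \]
therefore converges, and
\begin{equation}\label{E:MS}
\mathcal P(\varphi_s)=\mathcal R(s)-\int_{H\le0}F^++\int_{H>0}F^-=\mathcal R(s)-\frac{\cZ(\varphi_s)-\cZ(M(s)\varphi_s)}{ns}.
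\end{equation}
Here $\cZ(\xi)$ denotes the integral of $\xi^\flat$ over the slice $H=0$, which is holomorphic in $s$. In the situation of (ii) and at $s=0$, it agrees with the functional in the statement, because the Tamagawa numbers of $\mathbb G_m$ and $PA^\times$ are $1$ and $n$. From its definition, $\mathcal P$ is a Shalika functional on $I(\pi,s)$.

\vskip 5pt\noindent{\bf Step 3: $\mathcal P=J_\pi$.}
Fix a finite place $v$. Suppose first that the section is flat and that $\varphi_v$ is supported in the open orbit. Then $F^+=0$. For $\Re s\gg0$, only the big cell contributes to $E_s$ on $\bS(\A)$, so
\[ E_s^\psi(g)=\mu(g)^{-1}\int_{B(\A)}\varphi_s(\Delta g\,w\bn(X))\psi(-X)\,dX. \]
Since $\pi$ and $\pi^*$ are square-integrable, this function is integrable over $[PG]$, with integral $J_\pi(\varphi_s,s)$.

The formula also bounds the order of growth of $E_s^\psi$ independently of $s$. By Lemma \ref{L:asymp}(i), the exponents \eqref{E:exp} with $a_1>a_2$ do not occur in $u_i$ when $\Re s$ is large. By analytic continuation they can be discarded for all $s$. The other exponents have negative real part when $\Re s>0$. By Lemma \ref{L:asymp}(ii), $\int_{[PG]}E^\psi_s$ is meromorphic on $\Re s>0$. Thus $\mathcal P=J_\pi$ on these sections.

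Now fix the components away from $v$ and let $\varphi_v$ vary. The neighborhood of $0$ in Step 2 can be kept fixed, since $I(\pi_v,s)$ is irreducible near $0$. The difference $\mathcal P-J_\pi$ is a Shalika functional in $\varphi_v$ which kills the sections supported in the open orbit. By Lemma \ref{L:orbits}(ii), it vanishes for generic $s$.

So $J_\pi(\varphi_s,s)$ equals the right side of \eqref{E:MS} near $0$, which gives (ii). By the functional equation of $E_s$, that side is unchanged under $(\pi,\varphi_s,s)\mapsto(\pi^*,M(s)\varphi_s,-s)$. This gives (i).
\end{proof}

\section{\bf The Period Formula}\label{S:proof}

We return to the notation of the introduction. Put
\[ r(s,\phi)=L(s,\phi\otimes\phi^\vee)/L(s+1,\phi\otimes\phi^\vee). \]
Besides Thm. \ref{T:local}, we need the following local fact. Both are proved in Section \ref{S:general}, without using Thm. \ref{T:main}.

\begin{Prop}\label{P:sign}
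Suppose that $\Sigma_v\cong\Sigma_v^*$. The operator $r(s,\phi_{\Pi_v})^{-1}M$ on $\pi_v[\frac s2]\times\pi_v[-\frac s2]$ is holomorphic at $s=0$. Its value there is the scalar $\omega_{\pi_v}(-1)$ times a positive number.
\end{Prop}

\begin{Lem}\label{L:selfdual}
If $\cS\ne0$ on $\pi$, then $\pi\cong\pi^*$.
\end{Lem}

\begin{proof}
At almost every place, $A_v$ is split and $\mu_v$ is a square. So a twist of $\pi_v$ has an untwisted Shalika functional, and is self-dual by \cite{JR}. Hence $\pi_v\cong\pi_v^*$, and we conclude by strong multiplicity one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(ii) and (iii)]
By the lemma and fact (a) of Section \ref{S:prelim}, we may assume that $\Sigma\cong\Sigma^*$. Then $\pi=\pi^*$ as spaces of functions. Telescoping the Euler factors, we find both locally and globally that
\begin{equation}\label{E:tele}
\frac{L(s,\Pi,\Ex)}{L(s+1,\Pi,\Sy)}=\prod_{j=1}^k\frac{L(s+1-j,\Sigma,\Ex)}{L(s+j,\Sigma,\Sy)}.
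\end{equation}
In the same way, the product of the $r(s,\phi_{\Pi_v})$ over all places is
\[ \prod_{j=1}^k\frac{L(s+1-j,\Sigma\times\Sigma^\vee)}{L(s+j,\Sigma\times\Sigma^\vee)}. \]
By (a), the global factor $\epsilon(s,\Sigma\times\Sigma^\vee)$ is positive for real $s$. So at $s=0$ the functional equation shows that the factors with $j\ge2$ are positive. The factor with $j=1$ is negative, because of the simple pole. By Prop. \ref{P:sign}, $M(0)$ is a negative scalar. Since $M(0)^2=1$, we get $M(0)=-1$, and hence
\begin{equation}\label{E:res}
\Res_{s=0}J_\pi(\varphi_s,s)=-\tfrac2n\,\cZ(\varphi_0).
\end{equation}

Put $f''=\mu\cdot\overline{\pi(\iota)f'}\in\pi^*$. As $\iota h(x,y)\iota=h(x,-y)$, we have $\cS(f'')=\overline{\cS(f')}$. As $PG$ has Tamagawa number $2n$, we have $\beta(\pi(\iota g)f\otimes f'')=2n\langle\pi(g)f,f'\rangle$. Build $\varphi_s$ from the vector $f\otimes f''$, taking it spherical outside $T$ and as in Lemma \ref{L:slice} at the places of $T$. The signs $\mu_v(-1)^n$ have product $1$. By Cor. \ref{C:mero}, \eqref{E:tele} and the functional equation,
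\[ J_\pi(\varphi_s,s)=2n\prod_{j=1}^k\frac{L^T(j-s,\Sigma,\Ex)}{L^T(j+s,\Sigma,\Sy)}\prod_{v\in T}\Gamma_v(s)Z(s,c_v,\Phi_v). \]
The product over $T$ is holomorphic at $0$ by Thm. \ref{T:local}. The factors with $j\ge2$ are given by convergent Euler products. By (a), the factor with $j=1$ has a simple pole if $\Sigma$ is $\mu$-symplectic, and a zero otherwise.

It remains to compute $\cZ(\varphi_0)$. On the big cell $g=\sm10z1$, the quotient of the Tamagawa measures on $Q(\A)\backslash G(\A)$ is
\[ \Res_{s=1}\zeta^T(s)\cdot\prod_{v\in T}dz_v\prod_{v\notin T}\zeta_v(1)^{-1}dz_v. \]
On this cell, $\kappa\,n_{23}(y)\Delta g=\bar\bn(h(z,y))\kappa$. So a place $v\in T$ contributes $\int_{R_v}\tilde\Phi_v=\Phi_v(0)$. At $v\notin T$, \eqref{E:exchange} confines $y$ to integral matrices when $g$ is integral. The contribution is then $\zeta_v(1)^{-1}$ times the volume of the Grassmannian, which is $\prod_{i=1}^n\zeta_v(i)/\zeta_v(n+i)$. Thus
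\[ \cZ(\varphi_0)=n^2(\Delta^T)^{-1}\,\cS(f)\overline{\cS(f')}\prod_{v\in T}\Phi_v(0). \]
Substituting in \eqref{E:res} proves both (ii) and (iii).
\end{proof}

\section{\bf The Local Problem for Discrete Series}\label{S:ds}

From now on $F$ is local. In this section $\delta$ is an essentially square-integrable representation of $G_m$.

\begin{Prop}\label{P:fe}
We have $J^\natural_{\delta^*}(N\varphi,-s)\doteq J^\natural_\delta(\varphi,s)$, with a factor independent of $\varphi$.
\end{Prop}

\begin{proof}
We are free to rescale $\psi$ and to twist $\delta$ by powers of $|\cdot|$. Choose a number field with a place $v$ of completion $F$, such that $v$ is the only place above the corresponding place of $\mathbb Q$. Globalize $\mu$ and $\psi$, and globalize $B$ to an algebra ramified at no more than one other place, which is finite. By \cite[Ch. 1, Lemma 6.5]{AC} and \cite{B,BR}, we may take $\delta$ to be a local component of a cuspidal $\pi$ with cuspidal Jacquet-Langlands lift. For archimedean $F$ only Hecke characters and classical modular forms are needed.

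Factor Prop. \ref{P:global}(i) and use the global functional equations. At each place $v'$ we obtain $J^\natural_{\pi_{v'}^*}(N\varphi,-s)=u_{v'}(s)J^\natural_{\pi_{v'}}(\varphi,s)$, with $u_{v'}$ meromorphic. Almost all $u_{v'}$ are $1$, and $\prod u_{v'}\doteq1$.

Let $u_p$ be the product over the places above $p\le\infty$. By Cor. \ref{C:mero}, $u_\infty$ has no zeros or poles with large imaginary part, since the archimedean intertwining operators are holomorphic and invertible there. For finite $p$, the function $u_p$ has period $4\pi i/\log p$. Two arithmetic progressions with such steps, for different primes, meet at most once. So the zeros and poles of $u_p$ on a vertical line cannot all be cancelled by the other factors. Hence $u_p\doteq1$ for every finite $p$, and then also for $p=\infty$.
\end{proof}

\begin{Prop}\label{P:ds}
Suppose that $e(\delta)\ge0$. Then $\ord_{s=0}J^\natural_\delta$ is $1$ if $m$ is odd and $\eta(\phi_\delta)=1$, and is $0$ otherwise.
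\end{Prop}

\begin{proof}
If $e(\delta)>0$, this follows from Lemma \ref{L:temp}(i). Let $\delta$ be unitary. We must show that $J_\delta$ has a simple pole at $0$ if $m$ is even and $\eta(\phi_\delta)=1$, and no pole otherwise. Note that the leading coefficient at a pole is a Shalika functional which kills the sections supported in the open orbit.

Suppose that $m$ is odd. For $p$-adic $F$, a pole is excluded by Lemma \ref{L:orbits}(ii) and Casselman's square-integrability criterion. For archimedean $F$ we have $m=1$, and $J_\delta$ is entire.

Suppose that $m$ is even. By Lemmas \ref{L:orbits}(i), \ref{L:slice} and \ref{L:temp}(iii), the pole is at most simple. It occurs exactly when $\omega_\delta=\mu^n$ and $\int_{S/F^\times}c\,\theta^{-1}\ne0$ for some $c$.

If $F$ is archimedean, then $G=GL_2(\R)$, and $\eta(\phi_\delta)=1$ means $\omega_\delta=\mu$. The integral is a value of the Fourier transform of $c$ along the unipotent subgroup. If it vanished for all $c$, conjugation by the torus would make this transform vanish identically. That would give $c(1)=0$ for all $c$, which is absurd.

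Let $F$ be $p$-adic. Beuzart-Plessis and Wan \cite[Thm. 1.2 and \S4]{BW} show that the integral is non-zero for some $c$ if and only if $\delta$ has a Shalika functional, and that this property is preserved by the Jacquet-Langlands correspondence. So we may assume $D=F$. For trivial $\mu$, the result is then \cite[Thm. 1.3]{BW}. We give an argument for all $\mu$.

\vskip 5pt\noindent{\bf Case 1: $\delta\not\cong\delta^*$.}
Let $\rho$ be supercuspidal and suppose that $J_\rho$ has a pole at $0$. By Lemma \ref{L:orbits}(ii), $\rho$ is unitary of even rank, so it has a Shalika functional by the above. By \cite{PSP}, it is a component of a cuspidal representation with non-zero Shalika period. Thus $\rho\cong\rho^*$ by Lemma \ref{L:selfdual}.

Now $\delta$ is a quotient of a product of real twists of a unitary supercuspidal $\rho\not\cong\rho^*$. When we apply Lemma \ref{L:mult}(ii) to this product, all the functionals and intertwining operators are holomorphic at $0$. So $J_\delta$ is too.

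\vskip 5pt\noindent{\bf Case 2: $\delta\cong\delta^*$.}
Put $J_\pi^\sharp=\gamma(s,\pi,\Ex,\psi)J_\pi$. The order of $J^\sharp_\delta$ at $0$ is $-1$, $0$ or $1$, so it suffices to show that it is even. For generic $\pi_1,\pi_2$, the operator
\[ M^\sharp=\omega_{\pi_2}(-1)^{m_1}\gamma(0,\pi_1\times\pi_2^\vee,\psi)\,M \]
preserves Jacquet's Whittaker functionals, and $M^\sharp\circ M^\sharp=1$ \cite{Sh1}. We claim that for generic $\pi$, over any local field,
\begin{equation}\label{E:exact}
J^\sharp_{\pi^*}(M^\sharp\varphi,-s)=\mu(-1)^{m(m-1)/2}J^\sharp_\pi(\varphi,s).
\end{equation}
For $m=1$ this is the property just quoted. By Lemma \ref{L:mult},
\[ J^\sharp_{\pi_1\times\pi_2}=\omega_{\pi_1^*}(-1)^{m_2}\,(J^\sharp_{\pi_1}\star J^\sharp_{\pi_2})\circ M^\sharp_{23}. \]
The corresponding sign for $\pi_1^*\times\pi_2^*$ differs from this one by $\mu(-1)^{m_1m_2}$. So \eqref{E:exact} passes to products and to their subquotients. In particular it holds at archimedean places and for unramified representations. A supercuspidal representation can be globalized so as to be unramified at all other finite places \cite[Prop. 5.1]{Sh2}. Then Prop. \ref{P:global}(i) and the global functional equations give \eqref{E:exact} for it, with $\psi$ a component of a global character. This restriction on $\psi$ does not affect orders of poles. Thus \eqref{E:exact} holds for $\delta$.

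Identify $\delta^*$ with $\delta$. Then $M^\sharp$ is the identity at $s=0$. In the Whittaker model, $\beta$ is a multiple of
\[ \int W(g)W'(a g)\mu(g)^{-1}\,dg,\qquad a=\operatorname{diag}(\dots,1,-1,1), \]
taken over the mirabolic subgroup modulo the maximal unipotent subgroup \cite{Be}. So exchanging the two arguments multiplies $\beta$ by $\mu(a)=\mu(-1)^{m(m-1)/2}$. Hence \eqref{E:exact} reads $J^\sharp_\delta(M^\sharp\varphi,-s)=J^\sharp_\delta(\varphi,s)$, and the order is even.
\end{proof}

\section{\bf The Local Problem in General}\label{S:general}

Let $\pi$ be an irreducible unitary representation of $G_m$, with standard module $\Lambda=\delta_1\times\dots\times\delta_r$, where $\delta_i$ is a representation of $G_{m_i}$. Let $o(\pi)$ be the number of $i$ with $m_i$ odd and $\eta(\phi_{\delta_i})=1$.

\begin{Thm}\label{T:order}
(i) We have $\ord_{s=0}J_\pi^\natural=o(\pi)$.

(ii) The operator $N$ on $\pi[\frac s2]\times\pi[-\frac s2]$ is holomorphic at $s=0$, and its value there is a scalar in $\omega_\pi(-1)\R_{>0}$.
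\end{Thm}

\begin{proof}
(i) For a product $Y$ of essentially square-integrable representations, $Y^*$ is the product of the starred factors in the same order. Let $Y'$ be their product in the reverse order. Thus $\Lambda'$ is the standard module of $\pi^*$.

Give $\delta_i$ and $\delta_i^*$ the twists $s_i/2$ and $-s_i/2$, with independent variables $s_i$. Consider the products $Y$, in any order, which contain exactly one of $\delta_i,\delta_i^*$ for each $i$. Each gives a meromorphic functional $J^\natural_Y$ on $Y\times Y^*$. We claim that for any two such products,
\begin{equation}\label{E:weyl}
J^\natural_{Y_2}\circ N\doteq J^\natural_{Y_1}.
\end{equation}
If $Y_2$ is obtained from $Y_1$ by exchanging two neighbors, this holds because $N\otimes N$ preserves $\beta$ up to a constant. If it is obtained by starring the first factor, it follows from Lemma \ref{L:mult}(ii) and Prop. \ref{P:fe}. These two moves connect all the products, which proves the claim.

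Star the $\delta_i$ of negative exponent and sort the factors by decreasing exponent. We get a product $Y_+\times Y_0$, where $Y_+$ has positive exponents and $Y_0$ is tempered. Put $I_0=Y_0\times Y_0^*$. By (c),
\[ X=Y_+\times I_0\times Y_+' \]
is the standard module of the irreducible representation $\pi\times\pi^*$. By \eqref{E:weyl} and Lemma \ref{L:mult}(ii), we have on $X$
\begin{equation}\label{E:two}
J^\natural_\Lambda\circ N\doteq(J^\natural_{Y_+}\star J^\natural_{Y_0})\circ N.
\end{equation}
Both operators $N$ are holomorphic at the origin. We now put all $s_i=s$ and compare orders.

The operator on the left factors as $X\to\Lambda\times\Lambda'\to\Lambda\times\Lambda^*$, and the image of $\Lambda'\to\Lambda^*$ is $\pi^*$. So, up to a non-zero constant, the left side is the pullback of $J_\pi^\natural$ under
\[ X\longrightarrow\Lambda\times\Lambda'\longrightarrow I(\pi,s). \]
At $s=0$ the first map is non-zero by (b), so its image contains $\pi\times\pi^*$ as a subquotient. This subquotient has multiplicity one, so the composite is onto. Hence the left side of \eqref{E:two} has the same order as $J^\natural_\pi$.

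On the right, Lemma \ref{L:mult} and Prop. \ref{P:ds} show that $J^\natural_{Y_+}$ is holomorphic. They also show that $J^\natural_{Y_0}=s^{o(\pi)}(\ell+O(s))$ with $\ell\neq0$. The remaining normalizing factors are finite and non-zero, because the exponents of $Y_+$ are positive. So it suffices to show that the functional $(J_{Y_+}\star\ell)\circ M$ is non-zero on
\[ Y_+\times I_0\times N(Y_+')\subset Y_+\times I_0\times Y_+^*, \]
where $M$ exchanges the last two factors.

Let $Y_+$ be a representation of $G_a$. Sections of this induced representation live on the variety of flags $W_1\subset W_2$ in $V\oplus V$ with $\dim W_1=\operatorname{codim}W_2=a$. Our functional is an iterated integral. The product $\star$ integrates over the subspaces $W$ in the $\bS$-orbit of $U\oplus U$, where $\dim U=a$. Then $J_{Y_+}$ integrates over the complements $W_1$ of $W\cap(V\oplus0)$ in $W$. Finally $M$ integrates over the $W_2$ with $W_2\cap W=W_1$. Since $W=W_1+\bn(1)W_1$, these triples correspond bijectively to an open set of flags. On sections with small support in that open set, the functional is therefore the integral of $\beta\otimes\ell$, in a local trivialization, against a nowhere vanishing smooth density. As $\beta\neq0$ on $Y_+\otimes N(Y'_+)$, it is non-zero. This proves (i).

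(ii) First let $\pi=\delta$ be a discrete series. The value at $0$ is a non-zero scalar, by (b) and (c). Take a section supported in $\bP\bar\bn(B)$ with $\varphi(\bar\bn(Y))=\tilde\Phi(Y)v\otimes v$ and $\tilde\Phi\ge0$. From $w\bn(X)=\sm{-X^{-1}}10X\bar\bn(X^{-1})$ we get, for $s>0$,
\[ \langle M\varphi(1),v\otimes v\rangle=\omega_\delta(-1)\int_{G_m}\tilde\Phi(g)\,|\langle\delta(g)v,v\rangle|^2\,|g|^s\,dg. \]
The normalizing factor is positive for $s>0$, so the scalar is as claimed. Twisting $\delta$ by a power of $|\cdot|$ does not change it.

In general put $X(s)=\delta_1[\frac s2]\times\delta_1[-\frac s2]\times\dots\times\delta_r[\frac s2]\times\delta_r[-\frac s2]$. As in (i), the normalized operators give a map $p(s):X(s)\to\pi[\frac s2]\times\pi[-\frac s2]$ which is holomorphic and onto at $0$. By transitivity, $N\circ p(s)$ is a positive multiple of $p(-s)\circ\prod_iN_i$, where $N_i$ exchanges the two copies of $\delta_i$. Now put $s=0$.
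\end{proof}

\noindent{\bf \underline{Local components of discrete representations}}
\vskip 5pt

Now let $\pi,\Pi,\Sigma$ be the local components at $v$ of the representations in the introduction, with $\Sigma\cong\Sigma^*$. The parameters $\phi_\pi$ and $\phi_\Pi$ may differ, and we must compare them. Put $\mathcal I_j=\{\frac{j-1}2,\frac{j-3}2,\dots,\frac{1-j}2\}$. The irreducible summands $\sigma$ of $\phi_\Sigma$ have exponents in $(-\frac12,\frac12)$. Each contributes $u=\bigoplus_{x\in\mathcal I_k}\sigma[x]$ to $\phi_\Pi$. The number $m(\sigma)=k\dim\sigma/d$ is an integer, and the contribution $u'$ of $\sigma$ to $\phi_\pi$ is as follows (\cite[\S3]{B}, \cite{BR}).

\vskip 5pt\noindent
(1) If $d$ divides $\dim\sigma$, then $u'=u$.

\vskip 5pt\noindent
(2) Otherwise, suppose that $F$ is $p$-adic. Write $\sigma=\rho[e]\otimes S_t$, with $\rho$ a unitary irreducible representation of the Weil group, $e$ real, and $S_t$ the $t$-dimensional representation of $SL_2$. Let $l=d/\gcd(d,\dim\rho)$. Then $k=lk'$, and $t=al+b$ with $0<b<l$. We have
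\[ u'=\bigoplus_{(a',b')}\ \bigoplus_{x\in\mathcal I_{b'},\ y\in\mathcal I_{k'}}\rho[e+x+ly]\otimes S_{a'l}, \]
where $(a',b')$ runs over $(a+1,b)$ and $(a,l-b)$.

\vskip 5pt\noindent
(3) In the remaining case, $D$ is Hamilton's algebra, $\sigma=\chi$ is a character and $k=2k'$. Then $u'=\bigoplus_{y\in\mathcal I_{k'}}\chi[2y]\otimes\tau_1$, where $\tau_j$ is induced from the character $(z/|z|)^j$ of $\mathbb C^\times$.
\vskip 5pt

The parameters $\phi_\pi$ and $\phi_\Pi$ have the same determinant, and the same Artin $\gamma$-factors for $\phi\otimes\phi^\vee$ and for $\Ex$. In the $p$-adic case this holds because they have the same infinitesimal character. In case (3), $\tau_1$ and $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ have the same determinant and belong to constituents of one principal series, so it follows by multiplicativity.

Let $P(\phi)$ and $P'(\phi)$ be the orders of the poles at $s=0$ of
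\[ \frac{L(s,\phi,\Ex)}{L(s+1,\phi,\Sy)}\qquad\text{and}\qquad\frac{L(s,\phi,\Ex)L(s+1,\phi,\Ex)}{L(s,\phi,\Sy)L(s+1,\phi,\Sy)} \]
respectively, zeros being counted negatively. Then $P'$ is additive in $\phi$. If $\phi\cong\phi^*$, we have
\begin{equation}\label{E:PP}
2P(\phi)=\ord_{s=0}\gamma(s,\phi\otimes\phi^\vee,\psi)+P'(\phi).
\end{equation}
Let $n_\pm$ be the number of summands $\sigma$ with $m(\sigma)$ odd and $\eta(\sigma)=\pm1$. Thus $n_+=o_v$.

\begin{Lem}\label{L:comb}
If $k$ is odd, then $P(\phi_\pi)=P(\phi_\Pi)$ and $o(\pi)=n_+$. If $k$ is even, then $P(\phi_\pi)=P(\phi_\Pi)-n_++n_-$ and $o(\pi)=n_-$.
\end{Lem}

\begin{proof}
Write $\mathbf 1(\cdot)$ for the indicator of a condition. By \eqref{E:PP}, it suffices to check for each $\sigma$ that
\begin{equation}\label{E:check}
\begin{split}
P'(u')-P'(u)&=-2\eta(\sigma)\,\mathbf 1(k\text{ even},\ m(\sigma)\text{ odd}),\\
o(u')&=\mathbf 1(m(\sigma)\text{ odd},\ \eta(\sigma)=(-1)^{k-1}).
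\end{split}
\end{equation}
In case (1) this is immediate.

Consider case (2). The Clebsch-Gordan formula gives
\[ (\Ex-\Sy)(\rho[x]\otimes S_t)=(\Ex\rho-\Sy\rho)[2x]\otimes\sum_{j=0}^{t-1}(-1)^{t-1-j}S_{2j+1}. \]
The contributions at $s$ and at $s+1$ telescope. For real $x$ we obtain
\[ P'(\rho[x]\otimes S_t)=\eta(\rho)\big((-1)^{t-1}\mathbf 1(x=0)+\mathbf 1(x=-t/2)\big). \]
If $e\ne0$, all terms in \eqref{E:check} vanish. Let $e=0$, so that $\eta(\sigma)=(-1)^{t-1}\eta(\rho)$. For $x\in\mathcal I_{b'}$, the number $x+ly$ lies in $\frac l2\mathbb Z$ only if $x=0$. So only the pairs with $b'$ odd matter, and, with congruences modulo $2$,
\begin{align*}
P'(u)&=\eta(\rho)\big((-1)^{t-1}\mathbf 1(k\text{ odd})+\mathbf 1(t<k,\ t\not\equiv k)\big),\\
P'(u')&=\eta(\rho)\sum_{b'\text{ odd}}\big((-1)^{a'l-1}\mathbf 1(k'\text{ odd})+\mathbf 1(a'<k',\ a'\not\equiv k')\big).
\end{align*}
A term with $a'=0$ is zero, as it should be. If $a'\not\equiv k'$, then $a'<k'$ is equivalent to $t<k$. Put $m_0=l\dim\rho/d$, which is prime to $l$. Then $m(\sigma)=tk'm_0$, and $\rho\otimes S_{a'l}$ is a parameter for $G_{a'm_0}$.

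If $l$ is odd, exactly one pair has $b'$ odd. For it $a'\equiv t$, and $k'\equiv k$. So $P'(u')=P'(u)$, and \eqref{E:check} holds.

If $l$ and $t$ are even, no pair has $b'$ odd, and all terms in \eqref{E:check} vanish.

If $l$ is even and $t$ is odd, both pairs have $b'$ odd, $k$ is even, and $m(\sigma)\equiv k'$. The two values of $a'$ have opposite parities. So $P'(u')-P'(u)=-2\eta(\rho)\mathbf 1(k'\text{ odd})$ and $o(u')=\mathbf 1(k'\text{ odd},\ \eta(\rho)=-1)$, as required.

In case (3), put $\xi=\chi^2\mu^{-1}$. All terms vanish unless $\xi$ is $1$ or $\operatorname{sgn}$, so assume this. Then $P'(\chi[x])=-\mathbf 1(x<0)$ for $x\in\mathcal I_k$, and so $P'(u)=-k'$. We have $\wedge^2\tau_1=1$, $\operatorname{Sym}^2\tau_1=\operatorname{sgn}\oplus\tau_2$ and $L(s,\tau_2)=\Gamma_{\mathbb C}(s+1)$. For integral $x$ this gives
\[ P'(\chi[x]\otimes\tau_1)=\xi(-1)\mathbf 1(x=0)-2\cdot\mathbf 1(x<0). \]
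Hence $P'(u')=-k'+(1+\xi(-1))\mathbf 1(k'\text{ odd})$. Also $o(u')=\mathbf 1(k'\text{ odd},\ \xi=1)$. Since $m(\sigma)=k'$ and $\eta(\chi)=-\mathbf 1(\xi=1)$, this is \eqref{E:check}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
The factors $L(j,\Sigma,\Ex)$ and $L(j,\Sigma,\Sy)$ are finite for $j\ge1$. So \eqref{E:tele} gives $\ord_{s=0}\Gamma_v=P(\phi_\Pi)$. By Thm. \ref{T:order}(i) and Lemma \ref{L:comb},
\[ \ord_{s=0}(\Gamma_vJ_\pi)=P(\phi_\Pi)-P(\phi_\pi)+o(\pi)=n_+=o_v. \]
Apply Lemma \ref{L:orbits}(i) to the leading coefficient. It shows that this order is attained on one of the sections of Lemma \ref{L:slice}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sign}]
By Thm. \ref{T:order}(ii), we must show that the ratio $r(s,\phi_\pi)/r(s,\phi_\Pi)$ is finite and positive at $0$. With all factors taken for $\phi\otimes\phi^\vee$, we have
\[ r(s,\phi)=\gamma(s)^{-1}\epsilon(s)\,\frac{L(1-s)}{L(1+s)}. \]
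The factor $\gamma$ is the same for the two parameters, and so is the sign of $\epsilon$, by (a). The last quotient tends to $(-1)^j$, where $j$ is the order of the pole of $L(s,\phi,\Ex)L(s,\phi,\Sy)$ at $s=1$. Moreover
\[ j\equiv P(\phi)-\ord_{s=0}\gamma(s,\phi,\Ex,\psi)\pmod2. \]
So the ratio is finite and non-zero, with sign $(-1)^{P(\phi_\pi)-P(\phi_\Pi)}$. By Lemma \ref{L:comb}, this sign is $1$ or $(-1)^{n_++n_-}$. The summands with $\eta(\sigma)=0$ come in pairs $\sigma,\sigma^*$. Hence $n_++n_-\equiv\sum m(\sigma)=m$, which is even.
\end{proof}

This completes the proof of Thm. \ref{T:main}.

\section{\bf The Plancherel Formula}\label{S:planch}

We now prove Thm. \ref{T:planch}. Harish-Chandra's formula for a wave packet reads $f=\int f_\pi\,d\mu_G(\pi)$. Near a tempered representation $\pi_0=\delta_1\times\dots\times\delta_r$, use the coordinates $\pi=\delta_1[it_1]\times\dots\times\delta_r[it_r]$. On the set where the factors are distinct,
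\[ d\mu_G(\pi)=|\gamma^*(0,\pi\times\pi^\vee,\psi)|\prod_j\frac{dt_j}{2\pi}. \]
This follows from the formal degrees in \cite{HII} and the $\mu$-functions in \cite{Sh1,AP,Ar}; compare \cite[\S2.13]{BP}. Near $\pi_0$, the density is a smooth multiple of $\prod(t_j-t_l)^2$, taken over the $j<l$ with $\delta_j\cong\delta_l$.

By Lemma \ref{L:temp} and dominated convergence, with $z\in F^\times$,
\begin{equation}\label{E:limit}
\begin{split}
\Phi(0)\int_Sf\theta^{-1}&=\lim_{z\to0}\int_Sf(h)\Phi(zh)\theta(h)^{-1}dh\\
&=\lim_{z\to0}\ \lim_{s\to0^+}\int(\mu^n\omega_\pi^{-1})(z)\,Z(s,f_\pi,\Phi)\,d\mu_G(\pi).
\end{split}
\end{equation}
By a partition of unity, we may assume that $f_\pi$ is supported near $\pi_0$. By Lemmas \ref{L:slice} and \ref{L:mult} and Prop. \ref{P:ds}, the function $\gamma(s,\pi,\Ex,\psi)Z(s,f_\pi,\Phi)$ is smooth in $(s,t)$ near $0$.

Put $y_j=\frac s2+it_j$, $\lambda=-\log|z|_F$ and $n_j=\dim\phi_{\delta_j}$. The integrand in \eqref{E:limit} is then a smooth compactly supported function of $t$, depending smoothly on $s$, times
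\begin{equation}\label{E:kernel}
(\mu^n\omega_{\pi_0}^{-1})(z)\ e^{i\lambda\sum n_jt_j}\ \frac{\prod_{j<l,\ \delta_j\cong\delta_l}(y_j-y_l)^2}{\prod_{j<l,\ \delta_j\cong\delta_l^*}(y_j+y_l)\ \prod_{\eta(\phi_{\delta_j})=1}2y_j}.
\end{equation}

We expand this fraction one class $\{\delta,\delta^*\}$ at a time. If $\delta\not\cong\delta^*$, call the two groups of variables $y_1,\dots,y_p$ and $y'_1,\dots,y'_q$, with $p\ge q$. Cauchy's identity gives
\[ \frac{\prod_{j<l}(y_j-y_l)\prod_{j<l}(y'_j-y'_l)}{\prod_{j,l}(y_j+y_l')}=\pm\det\Big(\frac1{y_j+y'_1},\dots,\frac1{y_j+y'_q},1,y_j,\dots,y_j^{p-q-1}\Big)_{j}. \]
If $\delta\cong\delta^*$, we use Schur's identity
\[ \prod_{j<l}\frac{y_j-y_l}{y_j+y_l}=\operatorname{Pf}\Big(\frac{y_j-y_l}{y_j+y_l}\Big), \]
where the matrix is bordered by $\pm1$ if its size is odd. If moreover $\eta(\phi_\delta)=1$, then for each pair occurring in a term of the Pfaffian we use the second factor $y_j-y_l$ of the numerator:
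\[ \frac{(y_j-y_l)^2}{(y_j+y_l)y_jy_l}=\frac1{y_j}+\frac1{y_l}-\frac4{y_j+y_l}. \]
The fraction in \eqref{E:kernel} is now a finite sum. Each term is a polynomial times factors $(y_j+y_l)^{-1}$ with $\delta_j\cong\delta_l^*$ and factors $y_j^{-1}$ with $\eta(\phi_{\delta_j})=1$. No index occurs in two denominators of the same term.

As distributions on $\R$, when $\lambda\to+\infty$,
\[ e^{i\lambda t}\longrightarrow0,\qquad\frac{e^{i\lambda t}}{0^++it}=\int_{-\infty}^{\lambda}e^{iut}\,du\longrightarrow2\pi\,\delta_{t=0}. \]
So a term has limit $0$ unless every index occurs in one of its denominators. In a surviving term, each class has at most one unpaired index. Then $\pi_0\in\mathcal T$, and so $\omega_{\pi_0}=\mu^n$. The limit of such a term is a measure with smooth density on the subspace where $t_j+t_l=0$ for the pairs and $t_j=0$ for the unpaired indices. This subspace maps into $\mathcal T$, and almost all of its points are regular.

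It follows that \eqref{E:limit} is the integral of $\alpha_\pi(f_\pi,\Phi)$ against a measure on $\mathcal T$ which is carried by the regular points. We may therefore compute this measure at a regular $\pi_0$. There \eqref{E:kernel} consists of a single term, with $a$ factors $(y_j+y_l)^{-1}$ and $b$ factors $(2y_j)^{-1}$. Its limit gives the measure
\[ 2^{-b}\,\frac{|\gamma^*(0,\pi\times\pi^\vee,\psi)|}{\gamma^*(0,\pi,\Ex,\psi)}\prod_{j=1}^a\frac{dt_j}{2\pi}=\epsilon(\tfrac12,\pi,\Ex,\psi)^{-1}\,dm(\pi). \]
For the equality, note that $L(s,\pi,\Ex)>0$ for $s>0$ when $\pi\in\mathcal T$. We have shown that
\[ \Phi(0)\int_Sf\theta^{-1}=\int_{\mathcal T}\epsilon(\tfrac12,\pi,\Ex,\psi)^{-1}\alpha_\pi(f_\pi,\Phi)\,dm(\pi). \]

Near a regular point, $f_\pi$ can be any smooth compactly supported family of matrix coefficients with finitely many $K$-types. Hence $\alpha_\pi(c,\Phi)=0$ whenever $\Phi(0)=0$. This holds first for regular $\pi$, and then on all of $\mathcal T$ by continuity. So $\alpha_\pi^+$ is well defined and satisfies the stated formula. Translating $\Phi$ by an element of $S$ does not change $\Phi(0)$, which gives the equivariance. Finally, if $f(g)=\int_Gf_1(gx)\overline{f_1(x)}\,dx$ for a wave packet $f_1$, then
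\[ \int_Sf\theta^{-1}=\int_{S\backslash G}\Big|\int_Sf_1(hx)\theta(h)^{-1}dh\Big|^2dx\ge0. \]
Localizing near a regular point and using continuity again, we see that $\alpha^+_\pi$ is positive semi-definite. Thm. \ref{T:planch} is proved. \qed

\begin{thebibliography}{MOY}

\bibitem[Ar]{Ar} J. Arthur, {\em Intertwining operators and residues I}, J. Funct. Anal. 84 (1989).

\bibitem[AC]{AC} J. Arthur and L. Clozel, {\em Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).

\bibitem[AP]{AP} A.-M. Aubert and R. Plymen, {\em Plancherel measure for $GL(n,F)$ and $GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).

\bibitem[B]{B} A. I. Badulescu, {\em Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[BR]{BR} A. I. Badulescu and D. Renard, {\em Unitary dual of $GL(n)$ at archimedean places and global Jacquet-Langlands correspondence}, Compos. Math. 146 (2010).

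\bibitem[Be]{Be} J. Bernstein, {\em $P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$}, Lecture Notes in Math. 1041 (1984).

\bibitem[BL]{BL} J. Bernstein and E. Lapid, {\em On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).

\bibitem[BP]{BP} R. Beuzart-Plessis, {\em Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).

\bibitem[BW]{BW} R. Beuzart-Plessis and C. Wan, {\em A local trace formula for the generalized Shalika model}, Duke Math. J. 168 (2019); arXiv:1801.06572.

\bibitem[BH]{BH} C. Bushnell and G. Henniart, {\em Calculs de facteurs epsilon de paires pour $GL_n$ sur un corps local I}, Bull. London Math. Soc. 31 (1999).

\bibitem[D]{D} N. Duhamel, {\em Formule de Plancherel sur $GL_n\times GL_n\backslash GL_{2n}$}, arXiv:1912.08497.

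\bibitem[GT]{GT} W. T. Gan and S. Takeda, {\em On Shalika periods and a theorem of Jacquet-Martin}, Amer. J. Math. 132 (2010); arXiv:0705.1576.

\bibitem[H]{H} G. Henniart, {\em Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique}, Int. Math. Res. Not. (2010).

\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, {\em Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), and correction, ibid.

\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, {\em Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).

\bibitem[JM]{JM} H. Jacquet and K. Martin, {\em Shalika periods on $GL_2(D)$ and $GL_4$}, Pacific J. Math. 233 (2007).

\bibitem[JR]{JR} H. Jacquet and S. Rallis, {\em Uniqueness of linear periods}, Compositio Math. 102 (1996).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, {\em Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II (1990).

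\bibitem[JNQ]{JNQ} D. Jiang, C. Nien and Y. Qin, {\em Local Shalika models and functoriality}, Manuscripta Math. 127 (2008).

\bibitem[L]{L} E. Lapid, {\em A remark on Eisenstein series}, in Eisenstein series and applications, Progr. Math. 258 (2008).

\bibitem[LM]{LM} E. Lapid and Z. Mao, {\em A conjecture on Whittaker-Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).

\bibitem[M1]{M1} N. Matringe, {\em Shalika periods and parabolic induction for $GL(n)$ over a non-archimedean local field}, Bull. London Math. Soc. 49 (2017).

\bibitem[M2]{M2} N. Matringe, {\em Gamma factors of intertwining periods and distinction for inner forms of $GL(n)$}, J. Funct. Anal. 281 (2021).

\bibitem[MOY]{MOY} N. Matringe, O. Offen and C. Yang, {\em Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations}, arXiv:2509.00441.

\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, {\em Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

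\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, {\em Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113 (1995).

\bibitem[PSP]{PSP} D. Prasad and R. Schulze-Pillot, {\em Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, {\em Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Se]{Se} V. S\'echerre, {\em Proof of the Tadi\'c conjecture (U0) on the unitary dual of $GL_m(D)$}, J. Reine Angew. Math. 626 (2009).

\bibitem[Sh1]{Sh1} F. Shahidi, {\em Fourier transforms of intertwining operators and Plancherel measures for $GL(n)$}, Amer. J. Math. 106 (1984).

\bibitem[Sh2]{Sh2} F. Shahidi, {\em A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[Sh3]{Sh3} F. Shahidi, {\em On non-vanishing of twisted symmetric and exterior square $L$-functions for $GL(n)$}, Pacific J. Math. 181 (1997).

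\bibitem[W]{W} N. Wallach, {\em Real reductive groups II}, Academic Press (1992).

\end{thebibliography}

\end{document}
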